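\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\dist}{\mathsf{dist}}
\newcommand{\dtw}{\mathsf{dtw}}
\newcommand{\DTW}{\textsf{DTW}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Dynamic Time Warping:\\ A Superlinear Barrier for Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Dynamic Time Warping (DTW) is the standard way to compare time series that run at varying speeds. Exact algorithms save only subpolynomial factors over the quadratic dynamic program, which leaves approximation as the main hope for a fast worst-case algorithm. This hope has been realized for edit distance and for the Fr\'echet distance: both can be approximated within a constant factor in $O(n^{1+\eps})$ time.

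We show that DTW is different, by proving the first superlinear lower bounds for its randomized approximation on uncompressed sequences. For DTW with squared distances between two sequences of $n$ points on the line, every constant-factor approximation requires $n^{3/2-o(1)}$ time, and almost-linear time cannot achieve a factor of $n^{1/2-\eps}$. For $p$-th powers, $p>1$, the time bound is $n^{2-1/p-o(1)}$. These results assume the Orthogonal Vectors Hypothesis, or just its weaker analogue for Boolean formulas. For the remaining case $p=1$ we prove an unconditional bound in general metric spaces: an $\alpha$-approximation must evaluate $\Omega((n/\alpha)^{1+c})$ distances, for an absolute constant $c>0$.
\end{abstract}

\section{Introduction}
Dynamic Time Warping compares two sequences of points after stretching each of them in time in the most favorable way. It originated in speech recognition~\cite{Vin68} and is now a basic tool for mining time series~\cite{RCM12}. Its textbook algorithm takes quadratic time. Gold and Sharir~\cite{GS18} were the first to improve on this for points on the line, by a factor of $\log\log n$, and a polynomial improvement would contradict standard hypotheses~\cite{ABV15,AHVW16,BK15}. The closest relatives of \DTW{}, edit distance and the Fr\'echet distance, face the same barrier. For both of them it disappears once a constant-factor error is allowed, and the running time drops to nearly linear~\cite{AN20,HWZ26}.

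In this paper we prove that this does not happen for \DTW{}. With squared distances, a common choice in practice, even a crude approximation on the line needs about $n^{3/2}$ time, under a standard hypothesis. With plain distances in a general metric space, a polynomially superlinear lower bound holds without any hypothesis.

\subsection{Problem Statements}
Consider sequences $A=(a_1,\ldots,a_n)$ and $B=(b_1,\ldots,b_{n'})$ in a metric space with distance function $\dist$. A \emph{coupling} is a path of index pairs from $(1,1)$ to $(n,n')$ with steps $(1,0)$, $(0,1)$ and $(1,1)$. For a fixed rational $p\ge1$, its \emph{cost} is the sum of $\dist(a_i,b_j)^p$ over its pairs, and
\[
\dtw_p(A,B)=\min_{C\text{ coupling}}\ \sum_{(i,j)\in C}\dist(a_i,b_j)^p .
\]
The case $p=1$ is studied in~\cite{GS18}, and $p=2$ is the usual choice in time-series mining~\cite{RCM12}. In \emph{subsequence \DTW{}} one minimizes $\dtw_p(A,B')$ over all nonempty contiguous parts $B'$ of $B$.

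An \emph{$\alpha$-approximation} of a quantity $x$ is a randomized algorithm whose output lies in $[x,\alpha x]$ with probability at least $2/3$. A factor $\alpha$ for $\dtw_p$ corresponds to a factor $\alpha^{1/p}$ for its $p$-th root. Points on the line are given explicitly, as integers. Points in a general metric space are accessed through \emph{distance queries}, each of which names two positions, in the same sequence or in different ones, and returns the distance between their points.

Our conditional results start from the \emph{Formula-Pair} problem~\cite{AB18}. Its input is a Boolean formula $F(u,v)$ of size $s$ over $\{\wedge,\vee,\neg\}$, a list of $N$ assignments to the variables $u$, and a list of $N$ assignments to the variables $v$. The task is to decide whether some pair satisfies $F$.

\medskip\noindent\textbf{Formula-Pair Hypothesis.} \emph{There is no $\eps>0$ for which Formula-Pair has a bounded-error randomized algorithm with running time $N^{2-\eps}\poly(s)$.}
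\medskip

Orthogonality of two Boolean vectors is expressed by a formula of linear size, so the (randomized) Orthogonal Vectors Hypothesis, OVH, implies this hypothesis. If it fails, then satisfiability of arbitrary formulas on $r$ variables can be decided in $2^{(1-\Omega(1))r}\poly(s)$ time. We do not assume the Strong Exponential Time Hypothesis. Its recently announced refutation concerns CNF formulas of fixed width and does not by itself refute OVH; see the discussion in~\cite{HWZ26}.

\section{Summary of Our Results and Related Works}

\paragraph*{Prior Results.}
Exact \DTW{} requires $n^{2-o(1)}$ time under OVH~\cite{ABV15,BK15}, and under weaker assumptions about formulas~\cite{AHVW16}. Boneh, Golan and Kociumaka~\cite{BGK26} recently proved tight bounds for the exact problem when the distance is small, and for exact subsequence \DTW{} with a logarithmic threshold. On the positive side, Agarwal \emph{et al.}~\cite{AFPY16} gave near-linear approximation schemes for restricted families of curves. Kuszmaul~\cite{Kus19} gave an $O(n^\eps)$-approximation of $\dtw_1$ in $\widetilde O(n^{2-\eps})$ time for well-separated tree metrics.

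Much better approximations are known for related measures. In $O(n^{1+\eps})$ time, edit distance can be approximated within a polylogarithmic factor by an algorithm that only tests symbols for equality~\cite{AKO10}, and within a constant factor~\cite{AN20}. A recent preprint obtains the factor $1+\eps$ in $n^{1+o(1)}$ time~\cite{OAI26}. Edit distance with metric costs has a strongly subquadratic $(3+\eps)$-approximation~\cite{DKK26,MTW26}. The discrete Fr\'echet distance, which is the limit of $\dtw_p^{1/p}$ as $p\to\infty$, has a constant-factor approximation in $O(n^{1+\eps})$ time in any fixed dimension~\cite{HWZ26}.

Hardness of approximating \DTW{} was known for unrestricted, non-metric cost tables~\cite{ABV15}. For metric costs, the closest work is by Wang~\cite{Wang26}, who proved two lower bounds. The first excludes \emph{deterministic} strongly subquadratic approximations, by a reduction from a problem that is easy for randomized algorithms. The second, under OVH, is quadratic in the number of runs of a \emph{run-length encoded} input. The uncompressed length of those instances is itself at least quadratic in the number of runs. Thus, to our knowledge, no earlier result excludes a randomized almost-linear approximation scheme for $\dtw_p$, for any $p$.

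\paragraph*{Our Results and Related Works.}
Our main result concerns points on the line.

\begin{theorem}\label{thm:line}
Fix rationals $p>1$ and $0\le\gamma<\min\{1/2,\,1-1/p\}$, and put
\[
e=\min\{\,2-1/p-\gamma,\ 2-2\gamma\,\}.
\]
Under the Formula-Pair Hypothesis, for no $\eps>0$ is there an $O(n^\gamma)$-approximation of $\dtw_p$ that runs in $O(n^{e-\eps})$ time on two sequences of $n$ integers of magnitude $O(n^2)$.
\end{theorem}

For $p=2$ the exponent is $3/2-\gamma$. For constant factors the exponent tends to $2$ as $p$ grows, although the limiting measure can be approximated in nearly linear time. The same construction shows that for subsequence \DTW{}, a constant-factor approximation allows no polynomial saving over the quadratic exact algorithm.

\begin{theorem}\label{thm:sub}
Fix rationals $p\ge1$ and $0\le\gamma<1/2$. Under the Formula-Pair Hypothesis, for no $\eps>0$ is there an $O(n^\gamma)$-approximation of subsequence \textnormal{\DTW{}} that runs in $O(n^{2-2\gamma-\eps})$ time on two sequences of at most $n$ integers of magnitude $O(n^2)$.
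\end{theorem}

Both theorems are proved in Section~\ref{sec:line}. Several ingredients come from earlier work. Long runs were used to force matches by Braverman \emph{et al.}~\cite{BCKWY19} and by Wang~\cite{Wang26}, who also encoded formulas in run lengths. The central part of our sequences follows the periodic layout of~\cite{BGK26}, and the use of a forced change of parity goes back to Backurs and Indyk~\cite{BI16}. In a periodic layout, choosing among $\Lambda$ relative shifts costs about $\Lambda$, and this cost hides the contribution of a single satisfying pair. Our new step is to let the periodic signal fade in and out gradually, and to mark the permitted shifts by tiny changes of its peaks. This makes $n^{1-1/p}$ shifts available at a cost that does not grow with $n$.

Fading gains nothing when $p=1$. For this case we prove a different kind of bound in Section~\ref{sec:metric}.

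\begin{theorem}\label{thm:metric}
For $1\le\alpha\le n$, every $\alpha$-approximation of $\dtw_1$ for two sequences of $n$ points in a general metric space makes $\Omega\bigl((n/\alpha)^{1+1/20000}\bigr)$ distance queries in the worst case. This holds even if all distances are $0$ or $1$, and hence it holds for every $\dtw_p$.
\end{theorem}

With distances $0$ and $1$ a query is an equality test. Together with~\cite{AKO10}, the theorem therefore separates \DTW{} from edit distance unconditionally. Its core is a lower bound for a gap problem on series-parallel networks. Such problems were studied in property testing~\cite{FGL12}, and recursive hard distributions for them go back to Saks and Wigderson~\cite{SW86}; our analysis is self-contained.

We have not optimized the constant $1/20000$, and we do not know whether the exponent in Theorem~\ref{thm:line} is tight. Theorem~\ref{thm:metric} depends on the query model, and the case $p=1$ with explicitly given coordinates remains open.

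\section{Preliminaries, Tools, and the Formula Gadget}
We write $[N]=\{1,\ldots,N\}$. We describe a sequence as a list of \emph{items}, where the item $x^w$ stands for $w$ consecutive copies of the point $x$. An item is \emph{light} if its multiplicity $w$ is $1$, and \emph{heavy} otherwise. A \emph{pair of items} has one item from each sequence. Two such pairs, with indices $(i,j)$ and $(i',j')$, \emph{cross} if $i<i'$ and $j>j'$. A coupling \emph{joins} two items if it couples a copy of one with a copy of the other. The pairs joined by a coupling never cross.

\begin{observation}\label{obs:heavy}
A coupling of cost less than $w\delta^p$ joins every item of multiplicity at least $w$ to an item at distance less than $\delta$.
\end{observation}

Indeed, every copy of the item occurs in some pair of the coupling. In the other direction we use the following lemma.

\begin{lemma}\label{lem:pairs}
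Let $\mathcal P$ be a non-crossing set of pairs of items that contains the pair of first items and the pair of last items. Suppose that every heavy item occurs in $\mathcal P$, and only in pairs of equal points. If $r$ items do not occur in $\mathcal P$, and all distances are at most $\Delta$, then
\[
\dtw_p(A,B)\le r\Delta^p+\sum_{(x,y)\in\mathcal P}\dist(x,y)^p .
\]
\end{lemma}
\begin{proof}
Visit the pairs of $\mathcal P$ in order, each time stopping at the last copies of both items. The items strictly between two consecutive pairs are light. Pass them one at a time while the other sequence waits, paying at most $\Delta^p$ for each. Then traverse the next pair $(x,y)$. This costs $\dist(x,y)^p$ if both items are light, and nothing otherwise.
\end{proof}

A \emph{pattern} is a string of letters, each marked light or heavy. We write $\bar X$ for the pattern $X$ with all letters made light. Two patterns are \emph{compatible} if some non-crossing set of pairs of equal letters, one from each pattern, covers all heavy letters of both. The next lemma is a version of Wang's encoding of formulas~\cite{Wang26}. We can afford a large alphabet, which shortens the proof.

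\begin{lemma}\label{lem:gadget}
Given a formula $F$ of size $s$, there are patterns $X[u]$ and $Y[v]$, computable in $\poly(s)$ time from $u$ and from $v$ respectively, with the following properties.
\begin{enumerate}
\item[(a)] The light versions $\bar X$ and $\bar Y$ do not depend on $u$ and $v$.
\item[(b)] Both patterns begin with the same heavy letter, and both end with the same heavy letter. These two letters occur nowhere else in them.
\item[(c)] $X[u]$ and $Y[v]$ are compatible if and only if $F(u,v)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Spira's theorem~\cite{Spi71}, $F$ can be converted in polynomial time to an equivalent formula of depth $O(\log s)$, with binary gates $\wedge,\vee$ and with literals at the leaves. We use induction on this formula. The letters $\mathtt s,\mathtt a,\mathtt t$ are new at every node, and $\mathtt s,\mathtt t$ are heavy.

For a literal of $u$, take $X=\mathtt{s\,a\,t}$ and $Y=\mathtt{s\,t}$, where $\mathtt a$ is heavy exactly when the literal is false. A literal of $v$ is symmetric. At a gate, let $X_1,Y_1$ and $X_2,Y_2$ be the patterns of the two inputs; their alphabets are disjoint. For $\wedge$, take $X=X_1X_2$ and $Y=Y_1Y_2$. For $\vee$, take
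\[
X=\mathtt s\ X_1\ \bar Y_2\ \bar Y_1\ X_2\ \mathtt t,\qquad
Y=\mathtt s\ \bar X_1\ Y_1\ Y_2\ \bar X_2\ \mathtt t .
\]
At depth $d$ the lengths are less than $4^{d+1}$. Only (c) for $\vee$ needs an argument.

If the first input is true, pair $X_1$ with $Y_1$, then $\bar Y_2$ with $Y_2$, and then $X_2$ with $\bar X_2$. If the second is true, pair $X_1$ with $\bar X_1$, then $\bar Y_1$ with $Y_1$, and then $X_2$ with $Y_2$. In both cases also pair the outer letters.

Conversely, take a set of pairs showing that $X$ and $Y$ are compatible. A pair in $\bar Y_1\times Y_1$ would cross a pair in $\bar Y_2\times Y_2$, so one of these two kinds is absent. Suppose it is the first. Then all heavy letters of $Y_1$ are paired into $X_1$, and by (b) the first letters of $X_1$ and $Y_1$ are paired with each other. No later letter of $X_1$ can then be paired into $\bar X_1$. So the pairs in $X_1\times Y_1$ cover all heavy letters of both, and the first input is true. If the second kind is absent, the same argument with the last letters of $X_2$ and $Y_2$ shows that the second input is true.
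\end{proof}

\section{Hardness of Approximating Dynamic Time Warping on the Line}\label{sec:line}
We fix $p>1$ and reduce from instances of Formula-Pair whose lists may have different sizes.

\begin{lemma}\label{lem:reduction}
Let $F$ be a formula of size $s$, with lists $u_1,\ldots,u_N$ and $v_0,\ldots,v_{\Lambda-1}$, where $\Lambda\le N$ are both odd. Let $\alpha\ge1$ and $n\ge\kappa\cdot(\alpha N+\Lambda^{p/(p-1)})$, for a suitable $\kappa=\poly(s)$. In $n\poly(s)$ time one can construct a threshold $\tau$ and sequences $A,B$ of $n$ integers of magnitude $O(n^2)$, such that $\dtw_p(A,B)\le\tau$ if some pair satisfies $F$, and $\dtw_p(A,B)>\alpha\tau$ otherwise.
\end{lemma}

\subsection*{Preparations}
Apply Lemma~\ref{lem:gadget}, and put $\ell=|\bar X|+|\bar Y|+3$. Identify the letters of the patterns, and one additional letter $\#$, with distinct integers in $[\ell-1]$. The \emph{template} is the following list of $\ell$ light items:
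\[
\Pi=\#\ \ \ell\ \ \bar X\ \ \#\ \ \bar Y .
\]
We call the items $\#$ \emph{separators}, and the item of value $\ell$ the \emph{peak}. Set
\begin{gather*}
\tau=10\ell(2\ell)^p,\qquad W=\lfloor\alpha\tau\rfloor+1,\qquad
K=\lceil\Lambda^{p/(p-1)}\rceil,\qquad \delta=1/\lceil\Lambda^{1/p}\rceil,\\
t_0=K+2\Lambda,\qquad t_1=t_0+N+1,\qquad T=t_1+2\Lambda+K .
\end{gather*}
The \emph{amplitude} at time $t\in\{0,\ldots,T\}$ is $h(t)=\min\{1,\ t/K,\ (T-t)/K\}$.

Initially, both $A$ and $B$ consist of \emph{periods} $0,\ldots,T$, where period $t$ is $\Pi$ with all values multiplied by $h(t)$. We number the two separators of period $t$ by $2t$ and $2t+1$. \emph{Block} $a$ consists of the items that follow separator $a$, up to the next separator or the end. Thus an even block holds a peak and $\bar X$, and an odd block holds $\bar Y$. We now modify some periods of amplitude $1$. Heavy letters of patterns always get multiplicity $W$.
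\begin{enumerate}
\item In $A$, give multiplicity $W$ to the separators of periods $t_0,\ldots,t_1$. For each $i\in[N]$, replace $\bar X$ by $X[u_i]$ in period $t_0+i$.
\item In $A$, raise the peak of period $t_0$ to $\ell+\delta$ and the peak of period $t_1$ to $\ell+2\delta$. Give both of them multiplicity $\lceil W/\delta^p\rceil$.
\item In $B$, for each $t\in\{t_0,\ldots,t_1+2\Lambda\}$, give multiplicity $W$ to the separators of period $t$, and replace its $\bar Y$ by $Y[v_{t\bmod\Lambda}]$.
\item In $B$, for each $\lambda\in\{2,4,\ldots,2\Lambda\}$, raise the peak of period $t_0+\lambda$ to $\ell+\delta$ and the peak of period $t_1+\lambda-1$ to $\ell+2\delta$. These peaks stay light. They are all distinct, because $t_1-t_0$ is even.
\end{enumerate}
Since $\delta^{-p}\le2^p\Lambda$, both lengths are $O(\ell K+\ell NW)$, which is less than $n$ for a suitable $\kappa$. Append to each sequence one \emph{padding} item of value $0$ that brings its length to $n$. All values lie in $[0,2\ell]$. Multiplying them by $K/\delta$, and $\tau$ by $(K/\delta)^p$, gives integers of magnitude $O(n^2)$. We analyze the unscaled sequences.

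\subsection*{First Stage: From a Satisfying Pair to a Cheap Coupling}
Suppose that $F(u_i,v_j)=1$, and put $t=t_0+i$. As $\Lambda$ is odd, there is $\lambda\in\{2,4,\ldots,2\Lambda\}$ with $t+\lambda-1\equiv j\pmod\Lambda$. Then block $2t$ of $A$ contains $X[u_i]$, and block $b=2t+2\lambda-1$ of $B$ is $Y[v_j]$. We let $B$ run $\lambda$ periods ahead of $A$ until these blocks meet, and $\lambda-1$ periods ahead afterwards. Formally, we apply Lemma~\ref{lem:pairs} to the following pairs, listed in order.
\begin{itemize}
\item Pair the first item of $A$, whose value is $0$, with all items of periods $0,\ldots,\lambda-1$ of $B$.
\item For $a\le2t-2$, pair separator $a$ and block $a$ of $A$, item by item, with separator $a+2\lambda$ and block $a+2\lambda$ of $B$.
\item Pair separators $2t-1$ and $2t$ of $A$ with separator $b$ of $B$. Pair $X[u_i]$ with $Y[v_j]$ as in Lemma~\ref{lem:gadget}(c). Pair separators $2t+1$ and $2t+2$ of $A$ with separator $b+1$ of $B$.
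\item For $a\ge2t+2$, pair separator $a$ and block $a$ of $A$, item by item, with those numbered $a+2\lambda-2$ in $B$, as long as the latter exist.
\item Pair all items of the last $\lambda-1$ periods of $A$ with the last item of period $T$ of $B$, whose value is $0$. Finally, pair the two padding items.
\end{itemize}
The skipped blocks $2t-1$ and $2t+1$ of $A$ are light. The two heavy peaks of $A$ are paired with the peaks of periods $t_0+\lambda$ and $t_1+\lambda-1$ of $B$, which have the same values. Every modified period is paired only with periods of amplitude $1$. Hence all heavy items are paired, and only with equal points.

There are three contributions to the bound of Lemma~\ref{lem:pairs}. At most $3\ell$ items are unpaired, and they contribute at most $3\ell(2\ell)^p$. The $2\Lambda$ raised peaks of $B$ contribute at most $2\Lambda(2\delta)^p\le2^{p+1}$. Every other pair of unequal points involves a period of amplitude less than $1$. There are at most $2(K+2\Lambda)\ell\le6K\ell$ such pairs. Since $h$ changes by at most $1/K$ per period and vanishes at both ends, each of them has distance at most $2\ell\Lambda/K$. Together they contribute at most
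\[
6K\ell\Bigl(\frac{2\ell\Lambda}{K}\Bigr)^p=6\ell(2\ell)^p\,\frac{\Lambda^p}{K^{p-1}}\le6\ell(2\ell)^p .
\]
This is the step that needs $p>1$. The total is at most $\tau$.

\subsection*{Second Stage: From a Cheap Coupling to a Satisfying Pair}
Take a coupling of cost less than $W$. The only values of $B$ above $\ell$ are $\ell+\delta$ and $\ell+2\delta$. By Observation~\ref{obs:heavy}, each heavy peak of $A$ is therefore joined to a peak of $B$ with the same value. Fix two such peaks of $B$. They lie in periods $t_0+\lambda$ and $t_1+\lambda'$, where $\lambda$ is even and $\lambda'$ is odd.

Call an item \emph{inner} if it lies strictly between the two chosen peaks of its sequence. Inner items lie in modified periods, and they can be joined only to inner items or to the chosen peaks. Each of these has a value that is an integer or exceeds $\ell$, while a heavy inner item has an integer value below $\ell$. By Observation~\ref{obs:heavy}, every heavy inner item is joined to an inner item of the same value.

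List the joined pairs $(a,b)$ of inner separators in order. They cover all inner separators and do not cross. So the list starts at $(2t_0+1,\ 2t_0+1+2\lambda)$, ends at $(2t_1,\ 2t_1+2\lambda')$, and advances by steps $(1,0)$, $(0,1)$ and $(1,1)$. A step from $(a,b)$ obeys three rules.
\begin{enumerate}
\item[(i)] If $a$ is even, the step is not $(1,0)$. Otherwise the heavy letters in block $a$ of $A$ could be joined only to separator $b$.
\item[(ii)] If $b$ is odd, the step is not $(0,1)$, for the symmetric reason.
\item[(iii)] If $a$ is even, $b$ is odd and the step is $(1,1)$, then some pair satisfies $F$. Indeed, blocks $a$ and $b$ contain patterns $X[u_i]$ and $Y[v_j]$, and every heavy letter of either is joined to an equal letter of the other. So the patterns are compatible.
\end{enumerate}
Since $\lambda\ne\lambda'$, some step differs from $(1,1)$. The first such step starts at a pair whose entries have equal parity. By (i) and (ii), it ends at a pair $(a,b)$ with $a$ even and $b$ odd. This is not the last pair of the list, and by (i) and (ii) the next step is $(1,1)$. Rule (iii) now gives a satisfying pair. As $W>\alpha\tau$, Lemma~\ref{lem:reduction} follows. \qed

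\paragraph{Choosing the Parameters.}
Suppose that $\dtw_p$ has a $cn^\gamma$-approximation, with $c\ge1$, that runs in $O(n^{e-\eps})$ time. Since $e>1$, we may assume $e-\eps\ge1$. Take an instance of Formula-Pair with two lists of size $N$, made odd by repeating an entry. Put
\[
n=\bigl\lceil(2c\kappa N)^{1/(1-\gamma)}\bigr\rceil,\qquad \alpha=cn^\gamma,
\]
and let $\Lambda$ be the largest odd integer not exceeding $\min\{N,\,(n/(2\kappa))^{1-1/p}\}$. These values meet the requirements of Lemma~\ref{lem:reduction}. Also $N\ge n^{1-\gamma}/\poly(s)$, and therefore $N\Lambda\ge n^e/\poly(s)$.

Cover the second list by $\lceil N/\Lambda\rceil$ lists of size $\Lambda$. Apply the lemma to each, run the approximation $O(\log N)$ times, and compare the median output with $\alpha\tau$. This solves the instance with bounded error in time
\[
\frac N\Lambda\cdot n^{e-\eps}\log N\cdot\poly(s)\le N^{2}n^{-\eps}\log N\cdot\poly(s).
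\]
As $n\ge N$, this contradicts the hypothesis and proves Theorem~\ref{thm:line}. \qed

\subsection{Extension to Subsequence \DTW{}}
Here the choice of a part of $B$ supplies the shift for free, so we need no fading and can allow any $p\ge1$. Use the construction with $\Lambda=N$, $K=0$ and $h\equiv1$, without padding. Keep only periods $t_0,\ldots,t_1$ of $A$. Both lengths are at most $\kappa\alpha N$, and scaling by $1/\delta$ makes all values integers.

Given a satisfying pair, restrict the pairs of the first stage to periods $t_0+\lambda,\ldots,t_1+\lambda-1$ of $B$. They show that this part of $B$ is within cost $\tau$ of $A$. The second stage applies unchanged to any contiguous part of $B$, since it uses only the peaks and the inner items. With $n$ and $\alpha$ as above, an $O(n^{2-2\gamma-\eps})$-time approximation would solve Formula-Pair in $N^{2-\Omega(1)}\poly(s)$ time. This proves Theorem~\ref{thm:sub}. \qed

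\section{An Unconditional Lower Bound in General Metric Spaces}\label{sec:metric}
For $p=1$, large shifts cannot be cheap. By the triangle inequality, if a coupling contains $(i,j)$, then the lengths of the paths $a_1,\ldots,a_i$ and $b_1,\ldots,b_j$ differ by at most twice its cost. We therefore use another source of hardness, a gap problem on a network with hidden obstacles. We first bound the number of cells of the network that must be read, and then encode the network in two sequences.

\subsection*{Preparations}
Fix the constants $q=10^{-12}$, $\mu=10^6$ and $D=\mu/q=10^{18}$. For an integer $L\ge1$, put
\[
m=LD^{L+1},\qquad k=\tfrac12L\mu\,(0.995\mu)^L=\tfrac12\,m\,q^{L+1}\,0.995^L .
\]
Both are integers, and $k\le m$.

A \emph{cell} is either open or closed. A \emph{$0$-box} is a cell, an \emph{$i$-track} is a list of $i$-boxes, and an \emph{$(i+1)$-box} consists of two $i$-tracks with $D$ boxes each. The \emph{network} consists of $m/2^L$ $L$-tracks with $LD$ boxes each, so it has $m^2$ cells. The \emph{weight} of a cell is $1$ if it is closed and $0$ if it is open. The weight of a track is the sum of the weights of its boxes. The weight of an $(i+1)$-box, or of the network, is the minimum weight of its tracks.

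\begin{lemma}\label{lem:network}
Suppose that a randomized algorithm distinguishes networks of weight $0$ from networks of weight at least $k$, with success probability at least $0.66$. Then on some network it reads at least $1.0124^L\,m^2/(17k)$ cells in expectation.
\end{lemma}

A bound of $m^2/k$ would translate into a merely linear bound for \DTW{}, so everything depends on the factor $1.0124^L$. Informally, it arises as follows. To show that a box has positive weight one must find obstacles in both of its tracks, which doubles the work. But such boxes will be rare, and every other box will contain one obstructed track as a decoy. An algorithm that has found an obstacle in one track must then either waste time on the other track, or give up early and miss some of the rare boxes. We prove that the work is multiplied by at least $2.035$ instead of $2$, at every level.

\subsection*{First Stage: The Lower Bound for Networks}
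We define distributions $P_i$ and $Q_i$ on $i$-boxes. Let $\xi=1/(1000m)$. A cell is closed with probability $\xi$ under $P_0$, and with probability $1-\xi$ under $Q_0$. On an $i$-track of any length, $P_i'$ draws the boxes independently from $P_i$, and $Q_i'$ draws them independently from $(1-q)P_i+qQ_i$. Finally,
\[
P_{i+1}=\tfrac12\,(P_i'\otimes Q_i')+\tfrac12\,(Q_i'\otimes P_i'),\qquad Q_{i+1}=Q_i'\otimes Q_i' .
\]
All these distributions have full support.

\begin{lemma}\label{lem:weights}
A track of the network drawn from $P_L'$ has weight $0$ with probability at least $0.999$. If all tracks are drawn from $Q_L'$, the network has weight at least $k$ with probability at least $0.999$.
\end{lemma}
\begin{proof}
By induction, the expected weight under $P_i$ is at most $\xi D^i$. The expected weight of the track is thus at most $\xi m=0.001$, which gives the first claim.

Call an $i$-box \emph{hard} if its weight is at least $(0.995\mu)^i$. We show that a box drawn from $Q_i$ is hard with probability at least $0.999$. This holds for $i=0$. If it holds for $i$, then the number of hard boxes among $D$ boxes drawn from $Q_i'$ dominates a binomial variable of mean $0.999\mu$. By the Chernoff bound, it is below $0.995\mu$ with probability at most $\exp(-0.004^2\mu/2)=\exp(-8)<0.0005$. A union bound over two tracks completes the induction. Similarly, a track of the network has fewer than $L\mu/2$ hard boxes with probability at most $\exp(-L\mu/10)$. There are at most $m\le\exp(85L)$ tracks, and the second claim follows.
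\end{proof}

\paragraph{Measuring Information.}
A \emph{strategy} is a randomized decision tree that reads cells. Let $\pi$ be the partial assignment that it has read when it stops, and let $|\pi|$ be the number of cells read. For distributions $P,Q$ of full support, the \emph{likelihood ratio} is $R=Q(\pi)/P(\pi)$, where $P(\pi)$ is the probability that the input agrees with $\pi$. For every $Z$ determined by $\pi$ and the coins of the strategy,
\begin{equation}\label{eq:change}
\E_Q[Z]=\E_P[RZ],\qquad\text{and in particular}\quad \E_P[R]=1 .
\end{equation}
If the input has independent parts, a strategy on the whole input induces a strategy on each part, with the other parts serving as coins.

Put $\Gamma=10^6-1$, $\theta=q(\Gamma+1)=10^{-6}$ and $\eta=10^{-3}$. We use three nonnegative functions:
\[
\phi(R)=\frac{(R-1)^2}{R+\Gamma},\qquad f(R)=R-1-\ln R,\qquad G(x)=\max_{0\le\beta\le1}\,(\beta x-\eta\beta^2).
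\]
The function $\phi$ is convex, since it differs from $(\Gamma+1)^2/(R+\Gamma)$ by an affine function. We say that level $i$ has \emph{rate} $\rho$ if every strategy on an $i$-box satisfies
\[
\E_{P_i}\,\phi(R)\le\rho\,\E_{P_i}|\pi|,\qquad\text{where } R=Q_i(\pi)/P_i(\pi).
\]
Level $0$ has rate $2$, because $\phi(1)=0$ and $\phi(R)\le R+1$.

\begin{lemma}\label{lem:track}
Suppose that level $i$ has rate $\rho$, and put $\sigma=1.002\,q\rho$. For every strategy on an $i$-track of any length, the ratio $R'=Q_i'(\pi)/P_i'(\pi)$ satisfies
\[
\textnormal{(a)}\quad \E_{P_i'}\,f(R')\le\sigma\,\E_{P_i'}|\pi|,\qquad\qquad
\textnormal{(b)}\quad \E_{Q_i'}\,G(1-1/R')\le\sigma\,\E_{Q_i'}|\pi| .
\]
\end{lemma}
\begin{proof}
We drop the index $i$. Let $\pi_h$ be the part of $\pi$ in box $h$, and put
\[
R_h=\frac{Q(\pi_h)}{P(\pi_h)},\qquad r_h=1+q(R_h-1),\qquad \phi_h=\phi(R_h),\qquad w_h=\frac{R_h-1}{R_h+\Gamma}\in(-1,1).
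\]
Then $R'=\prod_hr_h$.

(a) From $\ln r\ge1-1/r$ and $r_h\ge q(R_h+\Gamma)$ we get $f(r_h)\le(r_h-1)^2/r_h\le q\phi_h$. Under $P'$, the ratios $R'$ and $r_h$ have mean $1$. Hence
\[
\E f(R')=-\E\ln R'=\sum_h\E f(r_h)\le q\sum_h\E\phi_h\le q\rho\,\E|\pi| .
\]

(b) Now $\E$ refers to $Q'$. Let $\E_h$ refer to the distribution obtained from $Q'$ by drawing box $h$ from $P$ instead. By~\eqref{eq:change}, $\E[Z]=\E_h[r_hZ]$. Put $U=\sum_hq\phi_h/r_h$ and $S=\sum_hw_h$, and write $S_+=\max\{S,0\}$. Since $r_h\ge1-q$,
\begin{equation}\label{eq:U}
\E U=q\sum_h\E_h\phi_h\le q\rho\sum_h\E_h|\pi_h|\le\frac{q\rho}{1-q}\,\E|\pi| .
\end{equation}
The identity $R_h-1=(\Gamma+1)w_h+\phi_h$ gives $r_h=1+\theta w_h+q\phi_h$. Therefore
\[
\frac1{r_h}=\frac{1-q\phi_h/r_h}{1+\theta w_h}\ge\Bigl(1-\frac{q\phi_h}{r_h}\Bigr)\exp(-\theta w_h),
\]
where the factor in parentheses lies in $(0,1]$. Multiplying over $h$, we obtain
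\begin{equation}\label{eq:split}
1-1/R'\le U+\theta S_+ .
\end{equation}

It remains to bound $S_+$. The product
\begin{equation}\label{eq:concave}
r_hw_h=w_h+q\phi_h=\frac{R_h-1}{\Gamma+1}-\Bigl(\frac1{\Gamma+1}-q\Bigr)\phi_h
\end{equation}
is a concave function of $R_h$. Follow all these quantities during the run, and consider a step that reads a cell of box $h$. Given the past, the law of the answer under $Q'$ is its law under $P$, reweighted by the ratio of the new and old values of $r_h$. Under $P$, the expected new value of $R_h$ is its old value. By Jensen's inequality, the change $\Delta$ of $w_h$ thus has nonpositive conditional mean under $Q'$. Since $(S+\Delta)_+^2\le S_+^2+2S_+\Delta+\Delta^2$, the step increases
\[
S_+^2-\sum_h\,(w_h^2-2w_h)
\]
by at most $2(S_++1-w_h)\Delta$, whose conditional mean is nonpositive. The displayed quantity starts at $0$, so at the end of the run
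\[
\E S_+^2\le\sum_h\E_h\bigl[r_hw_h^2-2r_hw_h\bigr]\le\frac3\Gamma\sum_h\E_h\phi_h=\frac{3}{\Gamma q}\,\E U .
\]
For the second inequality we used $r_hw_h^2=\phi_hr_h/(R_h+\Gamma)\le\phi_h/\Gamma$, and~\eqref{eq:concave} with $\E_hR_h=1$. It follows that $\E(\theta S_+)^2\le4\theta\,\E U$. By~\eqref{eq:split}, $G(1-1/R')\le U+(\theta S_+)^2/(4\eta)$. Hence $\E G(1-1/R')\le(1+\theta/\eta)\E U=1.001\,\E U$, and~\eqref{eq:U} completes the proof.
\end{proof}

\paragraph{Combining Two Tracks.}
The gain at each level comes from the next inequality. What matters is that the constant on its right side exceeds $4$.

\begin{lemma}\label{lem:ineq}
For $X,Y>0$, put $\Psi=Yf(X)+Xf(Y)$ and $\Phi=\frac{X+Y}2\,\phi\bigl(\frac{2XY}{X+Y}\bigr)$, and let $g(X)=X\,G(1-1/X)$. Then
\[
\Psi+g(X)+g(Y)+2.1\,(X-1)(Y-1)\ge4.08\,\Phi .
\]
\end{lemma}
\begin{proof}
Let $R=2XY/(X+Y)$. Suppose first that $X,Y\ge2000$. Then $f(X)\ge0.995X$ and $f(Y)\ge0.995Y$, so $\Psi\ge1.99XY$. Also $2.1(X-1)(Y-1)\ge2.09XY$. Since $R\ge1$, we have $\phi(R)\le R$ and $\Phi\le XY$, and the claim follows.

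Otherwise $R\le4000$. The function $t\mapsto tf(1/t)=1-t+t\ln t$ is convex, and $1/R$ is the average of $1/X$ and $1/Y$. Hence $\Psi\ge2XYf(R)/R=(X+Y)f(R)$. Moreover,
\[
f(R)\ge\frac{(R-1)^2}{2\max\{1,R\}}\ge\frac\Gamma{8000}\,\phi(R)\ge124\,\phi(R).
\]
So $\Psi\ge248\,\Phi$ and $0.04\,\Psi\ge4.08\,\Phi$. It remains to show that
\begin{equation}\label{eq:rest}
0.96\,\Psi+g(X)+g(Y)+2.1\,(X-1)(Y-1)\ge0 .
\end{equation}
This is clear unless the last term is negative. By symmetry, let $X=1-x$ and $Y=1+y$, with $0<x<1$ and $y>0$. Take $\beta=\min\{1,\,2.1x\}$. As $f(X)\ge x^2/2$,
\[
g(Y)\ge\beta y-\eta\beta^2Y\ge\beta y-0.01\,Yf(X).
\]
The left side of~\eqref{eq:rest} is therefore at least $y\,(0.95f(X)+\beta-2.1x)$. If $\beta=2.1x$, this is nonnegative. If $\beta=1$, use $\ln(3.2X)\le3.2X-1$ and $\ln3.2>1.16$ to get $f(X)\ge2.2x-1.04$. Then $0.95f(X)+1\ge2.09x+0.012\ge2.1x$.
\end{proof}

\begin{lemma}\label{lem:rate}
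Level $i$ has rate $2\,(q/2.035)^i$.
\end{lemma}
\begin{proof}
Suppose that level $i$ has rate $\rho$, put $\sigma=1.002\,q\rho$, and take a strategy on an $(i+1)$-box. Let $X$ and $Y$ be the likelihood ratios of its two tracks, and let $\E$ refer to $P_i'\otimes P_i'$. Relative to this distribution, $P_{i+1}$ has ratio $(X+Y)/2$ and $Q_{i+1}$ has ratio $XY$. By~\eqref{eq:change},
\[
\E_{P_{i+1}}\phi(R)=\E\Phi\qquad\text{and}\qquad\E[(X-1)(Y-1)]=0 .
\]
Under $P_i'\otimes Q_i'$, which has ratio $Y$, apply Lemma~\ref{lem:track}(a) to the first track and Lemma~\ref{lem:track}(b) to the second. This gives
\[
\sigma\,\E_{P_i'\otimes Q_i'}|\pi|\ge\E[\,Yf(X)+g(Y)\,].
\]
Adding the symmetric inequality and using Lemma~\ref{lem:ineq}, we get
\[
2\sigma\,\E_{P_{i+1}}|\pi|\ge\E[\Psi+g(X)+g(Y)]\ge4.08\,\E\Phi .
\]
So level $i+1$ has rate $\sigma/2.04\le q\rho/2.035$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:network}]
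Draw all tracks of the network independently from $Q_L'$. Let $\beta\in\{0,1\}$ indicate that the algorithm answers ``at least $k$''. Fix one track, with likelihood ratio $R'$. By Lemma~\ref{lem:weights}, drawing this track from $P_L'$ instead lowers the mean of $\beta$ by at least $0.3$. By~\eqref{eq:change}, this says that $\E[\beta(1-1/R')]\ge0.3$, and hence $\E G(1-1/R')\ge0.3-\eta\ge1/4$.

By Lemmas~\ref{lem:track}(b) and~\ref{lem:rate}, the expected number of cells read in this track is at least $2.035^L/(8.016\,q^{L+1})$. Summing over the $m/2^L$ tracks and substituting the value of $k$, we get at least
\[
\frac{m^2}{16.032\,k}\Bigl(\frac{2.035\cdot0.995}{2}\Bigr)^L\ge1.0124^L\,\frac{m^2}{17k}. \qedhere
\]
\end{proof}

\subsection*{Second Stage: From Networks to Sequences}
Arrange the cells in \emph{rows} $1,\ldots,m$ and \emph{lanes} $0,\ldots,m-1$. The boxes of a track follow one another along the rows, and parallel tracks lie side by side. An $i$-box then occupies an aligned group of $D^i$ rows and $2^i$ lanes. For $r\in[m-1]$, let $d_r=2^i$, where $i\le L$ is the largest integer such that $D^i$ divides $r$. A \emph{route} chooses a lane $\lambda_r$ in each row $r$, subject to
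\begin{equation}\label{eq:route}
\lfloor\lambda_r/d_r\rfloor=\lfloor\lambda_{r+1}/d_r\rfloor\qquad\text{for all } r\in[m-1].
\end{equation}
Inside a box, this confines the route to one track, and lets it move to any lane of that track between consecutive boxes of the track. So the weight of the network is the minimum number of closed cells on a route.

Couplings only move forward, so we shear this picture. Put $o_r=d_1+\cdots+d_{r-1}$; then $o_r\le m\sum_{i\ge0}(2/D)^i<2m$. Place the cell of row $r$ and lane $\lambda$ in \emph{column} $j=\lambda+o_r\in\{0,\ldots,3m-1\}$, and denote it by $(r,j)$. Let $J_r$ be the set of columns congruent to $o_r$ modulo $d_r$. In terms of $j_r=\lambda_r+o_r$, condition~\eqref{eq:route} becomes
\begin{equation}\label{eq:columns}
\text{exactly one } j\in J_r \text{ satisfies } j_r<j\le j_{r+1}.
\end{equation}

\paragraph{The Sequences.}
Our points are letters, and distinct letters are at distance $1$. Put
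\[
z=1000m^3,\qquad W=\lceil5\alpha mz/k\rceil,\qquad H=kW\in[5\alpha mz,\ 6\alpha mz].
\]
Row $r$ has its own letters $\mathtt x_{r,1},\ldots,\mathtt x_{r,k}$. Let $\Sigma$ list all $mk$ of these letters in lexicographic order. Every cell receives an independent, uniformly random \emph{key} $(i,h)\in[k]\times[z]$. A \emph{collision} occurs if two cells of the same column have keys with the same $h$. Its probability is at most $3m\cdot m^2/(2z)=0.0015$.

Column $j$ has a \emph{zone} $\mathcal Z_j$ of $z$ light items. Position $h$ of the zone holds $\mathtt x_{r,i}$ if $(r,j)$ is an open cell with key $(i,h)$; if there are several such cells, we take the smallest $r$. Each remaining position holds a letter that is used nowhere else.

We also use letters $\mathtt s,\mathtt t,\mathtt u,\mathtt v,\#$, a letter $\mathtt b_j$ for each column, and a letter $\mathtt e_r$ for each $r\in[m-1]$. Products below denote concatenation. Let $\mathcal S=\prod_{j=0}^{3m-1}\mathtt b_j\,\mathtt u\,\mathtt v$, and let $\mathcal S_r$ be $\mathcal S$ without the letters $\mathtt b_j$ for $j\in J_r$. Let $\mathcal T_r$ list these deleted letters in \emph{decreasing} order of $j$, and let $\mathcal E_j$ list the letters $\mathtt e_r$ with $j\in J_r$. Define
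\begin{align*}
\mathrm{Row}_r&=\mathtt s^H\ \Bigl(\prod_{i=1}^k\mathtt u\ \mathtt x_{r,i}^W\ \mathtt v\Bigr)\ \mathtt t^H,\\
\mathrm{Link}_r&=\mathcal S_r\ \mathcal T_r\ \mathtt e_r^H\ \mathcal S_r,\\
\mathrm{Col}_j&=\mathtt b_j^H\ \mathcal E_j\ \mathtt s\ \Sigma\ \mathtt u^H\ \mathcal Z_j\ \mathtt v^H\ \Sigma\ \mathtt t,\\
A&=\#\ \mathcal S\ \mathrm{Row}_1\ \mathrm{Link}_1\ \mathrm{Row}_2\cdots\mathrm{Link}_{m-1}\ \mathrm{Row}_m\ \mathcal S\ \#,\\
B&=\#\ \mathrm{Col}_0\cdots\mathrm{Col}_{3m-1}\ \# .
\end{align*}
Apart from the letters $\#$, there are at most $23m^2+3m(z+2mk+m+2)\le4mz$ light items. Both lengths are at most $9mH+4mz+2\le60\alpha m^2z$. For any $n\ge60\alpha m^2z$, we repeat the last $\#$ of each sequence to make its length $n$. Only the zones depend on the states and keys of the cells.

\begin{lemma}\label{lem:encode}
If the network has weight $0$ and there is no collision, then $\dtw_1(A,B)\le4mz$. If it has weight at least $k$, then $\dtw_1(A,B)\ge H$.
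\end{lemma}
\begin{proof}
Take a route of open cells $(r,j_r)$, and let $(i,h)$ be the key of $(r,j_r)$. We pair items of $\mathrm{Row}_r$ with equal items of $\mathrm{Col}_{j_r}$. Pair the two items $\mathtt s$ and the two items $\mathtt t$. Pair the factor $\mathtt u\,\mathtt x_{r,i}^W\,\mathtt v$ with $\mathtt u^H$, position $h$ of the zone, and $\mathtt v^H$. Pair the items $\mathtt x_{r,i'}^W$ into the first copy of $\Sigma$ for $i'<i$, and into the second for $i'>i$.

The heavy items of $B$ between the $\mathtt t$ of column $j_r$ and the $\mathtt s$ of column $j_{r+1}$ spell a substring of $\mathcal S$. By~\eqref{eq:columns}, it contains exactly one $\mathtt b_j$ with $j\in J_r$. Pair the items before $\mathtt b_j$ into the first $\mathcal S_r$ of $\mathrm{Link}_r$, and $\mathtt b_j$ itself into $\mathcal T_r$. Then pair $\mathtt e_r^H$ into $\mathcal E_j$, and the remaining items into the second $\mathcal S_r$. The heavy items of $B$ that come before or after all these pairs are paired into the two copies of $\mathcal S$, and the letters $\#$ are paired with each other. Lemma~\ref{lem:pairs} gives the first claim.

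For the second, suppose that a coupling costs less than $H$. By Observation~\ref{obs:heavy}, we can fix for each item of multiplicity $H$ an equal item joined to it, its \emph{partner}. The partners of $\mathtt s^H$ and $\mathtt t^H$ of $\mathrm{Row}_r$ lie in a single column $j_r$. Otherwise some $\mathtt b_j^H$ would lie between them, and its partner would have to be in $\mathrm{Row}_r$, which has no such letter.

The partner of $\mathtt e_r^H$ shows that some $j\in J_r$ satisfies $j_r<j\le j_{r+1}$. If there were two such columns, the partners of their items $\mathtt b_j^H$ would both lie in $\mathcal T_r$, and the two pairs would cross. So~\eqref{eq:columns} holds, and the integers $\lambda_r=j_r-o_r$ satisfy~\eqref{eq:route}. They stay in one aligned group of $2^L$ integers, and $2^L$ divides $m$. Hence they either form a route or all lie outside $\{0,\ldots,m-1\}$. In both cases there are at least $k$ rows $r$ for which $(r,j_r)$ is not an open cell.

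Consider such a row. The items $\mathtt u^H$ and $\mathtt v^H$ of column $j_r$ have their partners in $\mathrm{Row}_r$, and some item $\mathtt x_{r,i}^W$ lies between these partners. Its copies are coupled only into $\mathtt u^H\mathcal Z_{j_r}\mathtt v^H$, which contains no letter of row $r$. The row thus contributes at least $W$ to the cost. The total is at least $kW=H$, a contradiction.
\end{proof}

\paragraph{Simulating Distance Queries.}
Consider an $\alpha$-approximation that makes at most $T$ distance queries, and assume for now that $T\le m^2kz$. We turn it into an algorithm for networks. We draw the keys and run it on $A$ and $B$ for at most $T$ queries, answering these as described below. We report ``weight $0$'' if its output is less than $H$.

To \emph{expose} a cell is to read its state and look at its key. A position of $A$ or $B$ is \emph{known} if it lies outside the zones, or if it is named by the key of an exposed open cell. A query on two distinct positions is answered as follows.
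\begin{enumerate}
\item If both positions are known, compare their letters.
\item Suppose that one is the unknown position $h$ of $\mathcal Z_j$, the other is known to hold $\mathtt x_{r,i}$, and $(r,j)$ is an unexposed cell. \emph{Test} whether the key of this cell is $(i,h)$. Expose the cell if the test succeeds, or if this is its $(kz/2)$-th test. Answer $0$ if the test succeeded and the cell is open, and $1$ otherwise.
\item In all other cases, answer $1$.
\end{enumerate}

Fix the network and condition on the history of the simulation. The keys of the unexposed cells are then independent, and each is uniform on at least $kz/2$ untested values. So a test succeeds with probability at most $2/(kz)$. In addition, at most $2T/(kz)$ cells are tested $kz/2$ times. The expected number of cells read is therefore at most $4T/(kz)$, on every network.

If there is no collision, an answer can be wrong only when both positions are unknown and hold the same letter $\mathtt x_{r,i}$. For given $r$ and $i$, this prescribes the keys of two distinct unexposed cells. Summing over all letters and all queries, the probability of such an event is at most
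\[
T\cdot mk\cdot\Bigl(\frac2{kz}\Bigr)^2\le\frac{4m^3}{z}=0.004 .
\]
By Lemma~\ref{lem:encode}, and since $\alpha\cdot4mz<H$, the simulation distinguishes weight $0$ from weight at least $k$ with probability at least $2/3-0.0015-0.004>0.66$. Lemma~\ref{lem:network} now gives
\[
T\ge1.0124^L\,m^2z/68 .
\]
This bound also holds if $T>m^2kz$, because $k\ge1.0124^L$.

Finally, choose the largest $L$ with $60\alpha m^2z=60000\,\alpha m^5\le n$. (If there is none, then $n/\alpha=O(1)$ and the theorem is trivial.) Consecutive values of $m$ differ by a factor of at most $2D$, so $m^5=\Theta(n/\alpha)$. Since $D^{1/4000}<1.011$, we have $1.0124^L=\Omega(m^{1/4000})$. Hence
\[
T=\Omega\bigl(m^{5+1/4000}\bigr)=\Omega\bigl((n/\alpha)^{1+1/20000}\bigr),
\]
which proves Theorem~\ref{thm:metric}. \qed

\begin{thebibliography}{99}\small
\bibitem{ABV15} A.~Abboud, A.~Backurs, and V.~Vassilevska Williams. Tight hardness results for LCS and other sequence similarity measures. In \emph{Proc. FOCS}, 2015. See also arXiv:1501.07053.
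\bibitem{AB18} A.~Abboud and K.~Bringmann. Tighter connections between Formula-SAT and shaving logs. In \emph{Proc. ICALP}, 2018.
\bibitem{AHVW16} A.~Abboud, T.~D. Hansen, V.~Vassilevska Williams, and R.~Williams. Simulating branching programs with edit distance and friends, or: a polylog shaved is a lower bound made. In \emph{Proc. STOC}, 2016.
\bibitem{AFPY16} P.~K. Agarwal, K.~Fox, J.~Pan, and R.~Ying. Approximating dynamic time warping and edit distance for a pair of point sequences. In \emph{Proc. SoCG}, 2016.
\bibitem{AKO10} A.~Andoni, R.~Krauthgamer, and K.~Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. In \emph{Proc. FOCS}, 2010.
\bibitem{AN20} A.~Andoni and N.~S. Nosatzki. Edit distance in near-linear time: it's a constant factor. In \emph{Proc. FOCS}, 2020.
\bibitem{BI16} A.~Backurs and P.~Indyk. Which regular expression patterns are hard to match? In \emph{Proc. FOCS}, 2016.
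\bibitem{BGK26} I.~Boneh, S.~Golan, and T.~Kociumaka. Dynamic time warping in the low-distance regime. arXiv:2609.40249, 2026.
\bibitem{BCKWY19} V.~Braverman, M.~Charikar, W.~Kuszmaul, D.~P. Woodruff, and L.~F. Yang. The one-way communication complexity of dynamic time warping distance. In \emph{Proc. SoCG}, 2019.
\bibitem{BK15} K.~Bringmann and M.~K\"unnemann. Quadratic conditional lower bounds for string problems and dynamic time warping. In \emph{Proc. FOCS}, 2015.
\bibitem{DKK26} D.~Das, E.~Kipouridis, and T.~Kociumaka. Metric weighted edit distance: $(3+\eps)$-approximation in $\widetilde O_\eps(N^{1.6})$ time. arXiv:2609.20796, 2026.
\bibitem{FGL12} E.~Fischer, Y.~Goldhirsh, and O.~Lachish. Testing formula satisfaction. arXiv:1204.3413, 2012.
\bibitem{GS18} O.~Gold and M.~Sharir. Dynamic time warping and geometric edit distance: Breaking the quadratic barrier. \emph{ACM Trans. Algorithms}, 14(4), 2018. arXiv:1607.05994.
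\bibitem{HWZ26} H.~Huang, Z.~Wang, and S.~Zhang. Constant approximation of Fr\'echet distance in near-linear time. arXiv:2611.00240, 2026.
\bibitem{Kus19} W.~Kuszmaul. Dynamic time warping in strongly subquadratic time: Algorithms for the low-distance regime and approximate evaluation. In \emph{Proc. ICALP}, 2019.
\bibitem{MTW26} E.~Mader, B.~Tavasoli, and J.~Wang. A strongly subquadratic $(3+\eps)$-approximation for weighted edit distance over arbitrary metrics. arXiv:2609.14873, 2026.
\bibitem{OAI26} OpenAI. An almost-linear approximation scheme for edit distance. Preprint, \texttt{github.com/openai/math}, September 2026.
\bibitem{RCM12} T.~Rakthanmanon, B.~Campana, A.~Mueen, G.~Batista, B.~Westover, Q.~Zhu, J.~Zakaria, and E.~Keogh. Searching and mining trillions of time series subsequences under dynamic time warping. In \emph{Proc. KDD}, 2012.
\bibitem{SW86} M.~Saks and A.~Wigderson. Probabilistic Boolean decision trees and the complexity of evaluating game trees. In \emph{Proc. FOCS}, 1986.
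\bibitem{Spi71} P.~M. Spira. On time-hardware complexity tradeoffs for Boolean functions. In \emph{Proc. 4th Hawaii Symposium on System Sciences}, 1971.
\bibitem{Vin68} T.~K. Vintsyuk. Speech discrimination by dynamic programming. \emph{Cybernetics}, 4(1):52--57, 1968.
\bibitem{Wang26} J.~Wang. Fine-grained hardness of approximating dynamic time warping. arXiv:2610.09233, 2026.
\end{thebibliography}

\end{document}
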